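\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\Sp{\mathbb S}
\def\cH{\mathcal H}
\def\cU{\mathcal U}
\def\cK{\mathcal K}
\def\bH{\mathbf H}
\def\fe{\mathfrak e}
\def\fm{\mathfrak m}
\def\p{\partial}
\def\na{\nabla}
\def\de{\delta}
\def\ep{\epsilon}
\def\k{\kappa}
\def\lan{\langle}
\def\ran{\rangle}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Non-conical blow-ups of area-minimizing hypersurfaces]{Non-conical blow-ups of area-minimizing hypersurfaces in manifolds of Ricci curvature bounded below}
\author{Claude}
\date{Autonomous unpublished manuscript}

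\begin{abstract}
We show that a blow-up of an area-minimizing hypersurface in a non-collapsed Ricci limit space need not be a cone, and that the area density need not exist, in every ambient dimension $n+1\ge4$. The same happens at infinity in complete manifolds of positive Ricci curvature and almost Euclidean volume growth. For $n\ge8$ the non-conical blow-up can lie in the product of $\R^{n-1}$ with a two-dimensional cone. This answers questions of Ding and of Fiorani-Mondino-Semola. We also measure how far the monotonicity formula can fail: over $k$ dyadic scales its remainder is at most $C\sqrt k$, and the exponent $1/2$ is sharp.
\end{abstract}

\maketitle

\section{Introduction}

An area-minimizing hypersurface $M$ through the origin of $\R^{n+1}$ satisfies the monotonicity formula
\begin{equation}\label{mono}
\frac{\cH^n(M\cap B_R)}{R^n}-\frac{\cH^n(M\cap B_r)}{r^n}=\int_{M\cap B_R\setminus B_r}\frac{\lan\na\rho,\nu\ran^2}{\rho^n},
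\end{equation}
where $\rho$ is the distance from the origin and $\nu$ is the unit normal. Consequently the density of $M$ exists, every blow-up of $M$ is a cone, and $M$ is far from conical at only boundedly many dyadic scales. The theory of singular sets, from Federer's dimension reduction (see \cite{S}) to the work of Naber-Valtorta \cite{NV}, rests on these facts.

For manifolds with a lower Ricci bound and a lower volume bound, Bishop-Gromov comparison plays the role of \eqref{mono}, and all tangent cones of limit spaces are metric cones by Cheeger-Colding \cite{CC0,CC1}. Ding \cite{D} and Mondino-Semola \cite{MS} developed the regularity theory of area-minimizing hypersurfaces in such spaces. Fiorani-Mondino-Semola \cite{FMS} proved monotonicity for perimeter minimizers in RCD cones. By blowing up twice one finds that \emph{some} blow-up of a minimizer is a cone. The following questions remained.

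\begin{itemize}
\item[(Q1)] Does a perimeter minimizer in a non-collapsed RCD space have a density at every boundary point? Is every blow-down of a minimizer a cone, if the space has nonnegative Ricci curvature and Euclidean volume growth? (See \cite[\S1.1, \S1.2]{FMS}.)
\item[(Q2)] Is every blow-up a cone? Ding \cite[Remark after Theorem 6.2]{D} asked this for limits of area-minimizing hypersurfaces, when the ambient tangent cone is $\R^{n-1}\times C\Sp^1_c$ with $\Sp^1_c$ a circle of radius $c\le1$. The general question is recorded as open in the recent paper of Bellati-Wang \cite{BW}.
\end{itemize}

We answer these questions in the negative. An \emph{area-minimizing boundary} is the boundary of a set that minimizes perimeter under compactly supported variations. In a manifold diffeomorphic to $\R^{n+1}$ it is also an area-minimizing current. A \emph{blow-up} (\emph{blow-down}) of $M\subset N$ at $p$ is a limit of $r_j^{-1}(N,M,p)$ with $r_j\to0$ ($r_j\to\infty$). We call it a cone if the limit of $M$ is invariant under the dilations of the ambient cone.

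\begin{theorem}\label{T1}
Let $n\ge3$ and $\ep>0$.
\begin{itemize}
\item[(i)] There is a complete smooth metric on $N=\R^{n+1}$ with
\begin{equation}\label{amb}
\Ric>0,\qquad \cH^{n+1}(B_r(p))\ge(1-\ep)\omega_{n+1}r^{n+1}\quad\text{for all }r>0,
\end{equation}
and a smooth area-minimizing boundary $M\ni p$, such that some blow-down of $M$ is not a cone and $r^{-n}\cH^n(M\cap B_r(p))$ has no limit as $r\to\infty$.
\item[(ii)] There are complete manifolds $(N_i,p_i)$ diffeomorphic to $\R^{n+1}$ satisfying \eqref{amb}, and smooth area-minimizing boundaries $M_i\ni p_i$, which converge to $(N_\infty,M_\infty,p_\infty)$ with the following properties. The space $N_\infty$ is smooth away from $p_\infty$, and $M_\infty$ is an area-minimizing boundary. Some blow-up of $M_\infty$ at $p_\infty$ is not a cone, and $r^{-n}\cH^n(M_\infty\cap B_r(p_\infty))$ has no limit as $r\to0$.
\end{itemize}
\end{theorem}

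The cones in Ding's question are flat off a set of codimension two, so there is no spare curvature with which to perturb them. They occur nevertheless.

\begin{theorem}\label{T2}
Let $n\ge8$. There are complete manifolds $(N_i,p_i)$ diffeomorphic to $\R^{n+1}$ with $\Ric\ge0$ and $\inf_i\cH^{n+1}(B_1(p_i))>0$, and area-minimizing boundaries $M_i\ni p_i$, which converge to $(N_\infty,M_\infty,p_\infty)$ such that for some $r_j\to0$ and $\bar c\in(0,1)$
$$r_j^{-1}(N_\infty,M_\infty,p_\infty)\longrightarrow(\R^{n-1}\times C\Sp^1_{\bar c},M^*,o),$$
and $M^*$ is not a cone.
\end{theorem}

So under a lower Ricci bound no bounded monotone quantity can force blow-ups to be cones. Our last result shows what survives of \eqref{mono}. We replace $\rho$ by the Green distance, as in Colding \cite{C}.

\begin{theorem}\label{T3}
Let $n\ge2$, and let $N^{n+1}$ be complete with $\Ric\ge-n$ on $B_4(p)$. Let $b>0$ be such that $b^{1-n}$ is harmonic on $B_4(p)\setminus\{p\}$ and $\Lambda^{-1}\le b/d(p,\cdot)\le\Lambda$ on $B_2(p)\setminus\{p\}$. Then every area-minimizing boundary $M$ in $B_4(p)$ satisfies
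\begin{equation}\label{sqrt}
\int_{M\cap B_1(p)\setminus B_r(p)}\frac{\lan\na b,\nu\ran^2}{b^n}\le C(n,\Lambda)\sqrt{\log(1/r)}\qquad\text{for }0<r\le\tfrac12 .
\end{equation}
For $n\ge3$ there are $\Lambda,c>0$ such that, for every small $r$, the left side is at least $c\sqrt{\log(1/r)}/\log\log(1/r)$ in some example with $\Ric>0$.
\end{theorem}

If $\Ric\ge0$ and the volume growth is Euclidean, the Green function provides such a $b$ by \cite{LY}. Theorem \ref{T3} implies that at most $C\sqrt k$ of the first $k$ dyadic scales are far from conical (Corollary \ref{count}). Bellati-Wang \cite{BW} obtained such a count for the one-phase free boundary problem. There the error term is an integral over the ambient space. Here it is an integral over $M$ of a tensor that is controlled only in $L^2(N)$, and the main step is a trace estimate for it.

Let us describe the examples. In \S4 we find a fixed cone containing a minimal hypersurface that passes from one minimal cone at the vertex to another at infinity. By \eqref{mono} the area ratio increases along it. We then return the second cone to the first over a very large number of scales, during which the area ratio decreases, and repeat this cycle infinitely often. In \S3 we show that a change of the cross section of the ambient space, preserving its volume form, keeps the hypersurface exactly minimal during the return. The cost in Ricci curvature is quadratic in the speed of the return, hence summable. The cycles are assembled in \S5, and Theorem \ref{T3} is proved in \S6.

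Slow variation of a cross section with fixed volume form is the method of Colding-Naber \cite{CN}, which follows earlier examples of non-unique tangent cones by Perelman and Cheeger-Colding. Our proof of minimization is a variant of the arguments of Lawlor \cite{L} and De Philippis-Paolini \cite{DP}. See \cite{Mo,DJX} for minimizing hypersurfaces in cones and in manifolds asymptotic to cones.

\textbf{Remark.} In our examples $p_\infty$ is a singular point of $N_\infty$. We do not decide whether a non-conical blow-up can occur at a point where the ambient tangent cone is $\R^{n+1}$.

\section{Preliminary}

Until \S6, $C$ denotes constants depending only on $n$. Write the points of $\Sp^n\subset\R^{n-1}\times\mathbb C$ as $(x\omega,\sqrt{1-x^2}\,e^{i\phi})$ with $x\in[0,1]$ and $\omega\in\Sp^{n-2}$. Let $g_0$ be the unit metric of $\Sp^{n-2}$, and put
$$h^c=\frac{dx^2}{1-x^2}+x^2g_0+c^2(1-x^2)d\phi^2 .$$
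Then $h^1$ is the round metric, and the cone over $h^c$ is $\R^{n-1}\times C\Sp^1_c$.

Let $P$ be smooth on $[0,1]$, positive on $[0,1)$, equal to $1-\mu x^2$ near $0$, with $P(1)=0>P'(1)$. Set
$$h[P]=\frac{dx^2}{P}+x^2g_0+c_P^2P\,d\phi^2,\qquad c_P=\frac2{|P'(1)|}.$$
The choice of $c_P$ removes the cone angle along $\{x=1\}$. So $h[P]$ is a smooth metric on $\Sp^n$, and its volume form is $c_P\,d\mathrm{vol}_{h^1}$. Its Ricci eigenvalues are $-\frac12P''-\frac{n-2}{2x}P'$ and $\frac{n-3}{x^2}(1-P)-\frac1xP'$. Hence
\begin{equation}\label{RicP}
\Ric_{h[P]}\ge(n-1)\mu\,h[P]\qquad\text{if }P=1-\mu x^2-Q\text{ with }Q,Q',Q''\ge0 .
\end{equation}
We also use $h[P]$ for $P=(1-x^2)e^{2\psi(x,\phi)}$ with $\psi$ supported in $\{0<x<1\}$. Then $c_P=1$ and the volume form is that of $h^1$.

We treat two cases together. In each we fix a hypersurface $L\subset\Sp^n$, a signed distance $z$ from $L$, numbers $0<z_1<z_0$, a symmetry group $\Gamma$, and \emph{reference metrics}.

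\emph{Case I} (for Theorem \ref{T1}). Here $n\ge3$, the reference metric is $h^1$, and $L$ is the equator on which the last real coordinate vanishes. Take $z_1=\pi/3$ and $z_0=6/5$, and let $\Gamma=O(n-1)$ act on $\omega$. The level sets of $z$ have mean curvature $H_0(z)=-(n-1)\tan z$.

\emph{Case II} (for Theorem \ref{T2}). Here $n=8$, and the reference metrics are $h^c$ with $\frac12\le c\le1$. Put $x=\cos\theta$, $\theta_0=\arctan(1/\sqrt6)$ and $z=\theta-\theta_0$, so that $L=\{z=0\}=\Sp^1\times\Sp^6$. Take $z_1=\arctan(2/5)<z_0<\theta_0$, and let $\Gamma$ be generated by $O(7)$ and $\phi\mapsto-\phi$. For every $c$ the level sets of $z$ have mean curvature $H_0(z)=\cot\theta-6\tan\theta$.

In both cases $L$ is minimal. We identify $\cU=\{|z|\le z_0\}$ with $L\times[-z_0,z_0]$.

\begin{lemma}\label{angle}
There is a smooth odd function $\alpha$ on $[-z_1,z_1]$ with $\alpha(z_1)=\pi/2$ such that $D_0=(n-\alpha')\sin\alpha+H_0\cos\alpha$ satisfies $zD_0(z)\ge c_0z^2$ for some $c_0>0$.
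\end{lemma}
\begin{proof}
In Case I take $\alpha=3z/2$. Then $\tan\alpha\ge\frac32\tan z$ for $0<z<z_1$, and $\frac32(n-\frac32)>n-1$.

In Case II put $t=\tan z$ and $\alpha=\arg(1-\frac{25}4t^2+\frac92it)$. Then
$$\alpha'=\frac92\cdot\frac{(1+t^2)(1+\frac{25}4t^2)}{(1-\frac{25}4t^2)^2+\frac{81}4t^2}\le\frac92 .$$
For $0<z<z_1$ put $q=\sqrt6\,t\in(0,1)$. The addition formula gives
$$|H_0(\pm z)|\le H_0(-z)=7t\Big(\frac1{1-q}+\frac1{1+q/6}\Big)<7t\,\frac{2+q-q^2}{1-q^2}\le7t\,\frac{9/4}{1-q^2}\le\frac72\tan\alpha .$$
So $zD_0>0$ for $0<|z|<z_1$, and clearly also for $|z|=z_1$. Finally $D_0'(0)=\frac{63}4-14>0$.
\end{proof}

Let $h_s$, $s\in\R$, be a family of metrics on $\Sp^n$, and put $\rho=e^s$. We consider
$$g=d\rho^2+\rho^2h_s=e^{2s}(ds^2+h_s).$$
Suppose that the volume form of $h_s$ is $e^{-nW(s)}$ times a fixed form, and let $\k=W'$. Then $S=\frac12h_s^{-1}\p_sh_s=-\k I+S_0$ with $\tr S_0=0$. The level sets of $\rho$ have shape operator $(I+S)/\rho$. By the Riccati, Codazzi and Gauss equations, the radial, mixed and tangential blocks of $\rho^2\Ric_g$ in an orthonormal frame are
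\begin{equation}\label{blocks}
n(\k'+\k-\k^2)-|S_0|^2,\qquad \dv_{h_s}S_0,\qquad \Ric_{h_s}-(n-1)(I+S)-\p_sS+n\k(I+S).
\end{equation}

For a small function $u$ on $\R\times L$ let $\Sigma_u=\{z=u(s,y)\}\subset\R\times\cU$. Let $\nu$ be its unit normal in $ds^2+h_s$, pointing towards increasing $z$. The mean curvature of $\Sigma_u$ in $g$ is $\rho^{-1}\bH[u,h]$, where
$$\bH[u,h]=\dv\nu+n\lan\nu,\p_s\ran$$
is computed in $ds^2+h_s$. If $u=0$, or if $u$ and $h$ do not depend on $s$, this is the mean curvature of the slice in $(\Sp^n,h_s)$.

We write $\|\cdot\|_s$ for the $C^{6,1/2}$ norm of functions on $[s-1,s+1]\times L$, and for the $C^{10}$ norm of tensors on $[s-1,s+1]\times\cU$. The subscript is dropped for objects independent of $s$. We write $|\cdot|_k$ for the supremum, over the slice at time $s$, of all derivatives of order at most $k$. These include $s$-derivatives and are measured with $h_s$.

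\section{Area-minimizing hypersurfaces in slowly varying cones}

Let $h_s$ be a smooth family as above with $W$ bounded, and let $u$ be smooth. We measure the error and the speed of the pair $(u,h)$ by
$$\fe=|\bH|_2,\qquad \fm=|\p_sh|_1+|\p_s\bH|_1+\fe\,|\p_su|_2,\qquad\text{where }\bH=\bH[u,h].$$

\begin{proposition}\label{correct}
There is $\ep_1=\ep_1(n)>0$ with the following property. Suppose that for each $s$ there is a reference metric $h^c$ with
\begin{equation}\label{close}
\|h-h^c\|_s+\|u\|_s\le\ep_1 .
\end{equation}
Then there is a smooth family $\tilde h_s$, with the same volume forms as $h_s$, equal to $h_s$ outside $\cU$, and with $|\tilde h-h|_2\le C\fe$, such that $g=d\rho^2+\rho^2\tilde h_s$ has these properties.
\begin{itemize}
\item[(i)] Together with the point $\rho=0$, the hypersurface $\Sigma_u$ is an area-minimizing boundary.
\item[(ii)] $\Ric_g>0$ at every $s$ at which $\k>0$ and, for some $\de\in(0,1]$,
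\begin{equation}\label{crit}
\Ric_{h_s}\ge(n-1+\de)h_s,\qquad\fe\le\ep_1\de,\qquad\fm^2\le\ep_1\de\k,\qquad|\k'|\le\k/2 .
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
\emph{The correction.} Put $\zeta=z-u$. Let $d'\zeta$ be the differential of $\zeta$ on the slice, and let $\xi=d'\zeta/|d'\zeta|_{h_s}$. Fix a cutoff $\chi(z)$ supported in $(-z_0,z_0)$ and equal to $1$ on $[-z_1,z_1]$. For a function $f$ on $\R\times L$ set
$$\tilde h=e^{2\psi}(h-\xi^2)+e^{-2(n-1)\psi}\xi^2,\qquad\psi=\chi\,\zeta f .$$
This preserves the volume form, and $\tilde h=h$ at the points of $\Sigma_u$.

To first order in $\psi$ we have $\tilde h-h=\psi T$ with $T=2h-2n\xi^2$. The tangential derivatives of $\tilde h-h$ vanish on $\Sigma_u$. So the second fundamental form of $\Sigma_u$ changes by exactly $\frac12\nu(\psi)\,T$. Now $T$ is trace free, and $\nu$ lies in the plane spanned by $\p_s$ and the dual of $\xi$. Hence $\tr_{\Sigma_u}T=-T(\nu,\nu)=2(n-1)\xi(\nu)^2$, and
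$$\bH[u,\tilde h]=\bH[u,h]+(n-1)\,\xi(\nu)^2\,|d\zeta|\,f .$$
The coefficient of $f$ is close to $n-1$. We choose $f$ so that the right side vanishes. Then $\Sigma_u$ is minimal, and differentiating the formula for $\tilde h$ gives
\begin{equation}\label{tildeh}
|\tilde h-h|_2\le C\fe\le C\ep_1,\qquad|\p_s\tilde h|_1\le C\fm .
\end{equation}

\emph{Proof of} (i). We work in $ds^2+\tilde h_s$. On the strip $\{|\zeta|\le z_1\}$ let $X$ be the unit vector field in the direction of
$$\cos\alpha(\zeta)\,\frac{\na\zeta}{|\na\zeta|}+\sin\alpha(\zeta)\,\p_s .$$
It equals $\pm\p_s$ where $\zeta=\pm z_1$. Extend it by $\pm\p_s$ to the two sides of the strip. Then $Z=e^{-s}X$ is a locally Lipschitz unit field for $g$, and $\dv_gZ=e^{-s}D$ with $D=\dv X+n\lan X,\p_s\ran$.

Outside the strip $D=\pm n(1-\k)$, and $|\k|\le C\ep_1$ by \eqref{close}. In the strip $D$ is smooth, and it equals $D_0(z)$ when $u=0$ and $\tilde h=h^c$. By \eqref{close} and \eqref{tildeh}, $D-D_0(\zeta)$ has $C^1$ norm at most $C\ep_1$. On $\Sigma_u$ we have $X=\nu$, and $|X|\equiv1$, so $D=\bH[u,\tilde h]=0$ there. Therefore $|D-D_0(\zeta)|\le C\ep_1|\zeta|$, and Lemma \ref{angle} gives $\zeta D\ge0$ for small $\ep_1$.

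Let $E$ be the side of $\Sigma_u$ on which $z<u$. We have shown that $\dv_gZ\le0$ in $E$ and $\dv_gZ\ge0$ outside $E$, while $Z$ is the outer normal on $\p E$. If $F$ differs from $E$ only in a compact subset of $B_R$, the divergence theorem gives
$$\mathrm{Per}(F;B_R)-\mathrm{Per}(E;B_R)\ge\int_{F\setminus E}\dv_gZ-\int_{E\setminus F}\dv_gZ\ge0 .$$
The point $\rho=0$ contributes nothing, since the spheres around it have area $O(\rho^n)$.

\emph{Proof of} (ii). We have $\fm\ge|\p_sh|_0\ge\k$. So \eqref{crit} implies $\k\le\fm\le\ep_1\de$. Apply \eqref{blocks} to $\tilde h$ and use \eqref{tildeh}. The radial block is at least $n\k/4-C\fm^2\ge\k/2$. The tangential block is at least $\de-C(\fe+\fm)\ge\de/2$. The square of the mixed block is at most $C\fm^2\le C\ep_1\de\k$. For small $\ep_1$ the Ricci tensor is therefore positive definite.
\end{proof}

\section{Non-conical minimal hypersurfaces in metric cones}

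Fix a small $\de_0>0$. Let $h^\flat=(1-\de_0)^2h^1$ in Case I, and $h^\flat=h^{1/\sqrt2}$ in Case II. Up to a constant factor, the linearization of $\bH[\cdot,h^\flat]$ at $u=0$ is
$$\mathcal L=\p_s^2+n\p_s+J,$$
where $J$ is the Jacobi operator of $L$ in $h^\flat$.

On $\Gamma$-invariant functions the kernel of $J$ is one-dimensional. In Case I it is spanned by the invariant linear function on the equator. In Case II the Jacobi operator of $L$ in $h^c$ acts on functions of $\phi$ as
\begin{equation}\label{Jc}
7c^{-2}\p_\phi^2+14,
\end{equation}
so the invariant kernel for $c=1/\sqrt2$ is spanned by $\cos\phi$. Let $w_0$ span the kernel, with $\|w_0\|_{L^2}=1$.

By a \emph{link} for a metric $h$ on $\cU$ we mean a $\Gamma$-invariant function on $L$ whose graph is minimal in $h$. The next lemma is a center manifold reduction (compare \cite{Mi}). We include the proof.

\begin{lemma}\label{orbit}
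Let $\eta>0$ be small. Let $\mathcal M$ be a set of smooth $\Gamma$-invariant metrics on $\cU$ with $\|h-h^\flat\|\le\eta^2$, and let $h^\circ\in\mathcal M$. Suppose that each $h\in\mathcal M$ has two links $u_h^\pm$ with $\|u^\pm_h\|\le\eta^2$, and that $u_h^\pm\to u^\pm_{h^\circ}$ as $h\to h^\circ$. Suppose also that no Lipschitz path of links for $h^\circ$ joins $u^-_{h^\circ}$ to $u^+_{h^\circ}$.

Then for all $h\in\mathcal M$ close to $h^\circ$ there is a smooth solution $U_h$ of $\bH[U_h,h]=0$ on $\R\times L$ with
\begin{equation}\label{Ubound}
\sup_s\|U_h\|_s+\int_\R\|\p_sU_h\|_s\,ds\le C\eta .
\end{equation}
Moreover $U_h\to U_{h^\circ}$ locally in $C^6$ as $h\to h^\circ$, and $\p_sU_{h^\circ}\not\equiv0$.
\end{lemma}

\begin{proof}
Write the equation as $\mathcal Lu=\mathcal N(u,h)$. Suppose $\|u\|_s,\|\tilde u\|_s\le C\eta$ and $h,\tilde h\in\mathcal M$. Then in $C^{4,1/2}([s-1,s+1]\times L)$,
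\begin{equation}\label{N}
\|\mathcal N(u,h)\|\le C\eta^2,\qquad\|\mathcal N(u,h)-\mathcal N(\tilde u,\tilde h)\|\le C\big(\eta\|u-\tilde u\|_s+\|h-\tilde h\|\big).
\end{equation}

Consider $\Gamma$-invariant functions orthogonal to $w_0$ on every slice. On them the eigenvalues $\mu$ of $J$ are nonzero, so the roots of $m^2+nm+\mu=0$ stay a definite distance from the imaginary axis. By Fourier expansion and Schauder estimates, $\mathcal L$ is invertible on such functions, from bounded $C^{6,1/2}$ to bounded $C^{4,1/2}$. The inverse is also bounded for the norms weighted by $e^{-\beta|s|}$, for some small $\beta>0$. The same holds for $\p_s+n$ on functions of $s$, with a gain of one derivative.

Fix a smooth bounded function $\Theta$ on $\R$ with bounded derivatives, equal to the identity on $[-1,1]$. Given $a_0\in\R$, we look for $a(s)$ with $a(0)=a_0$, and for $w\perp w_0$, such that
\begin{equation}\label{sys}
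(\p_s+n)a'=\lan\mathcal N(\bar u,h),w_0\ran,\qquad\mathcal Lw=\mathcal N(\bar u,h)^\perp,\qquad\bar u=\eta\,\Theta(a/\eta)\,w_0+w .
\end{equation}
We regard this as a fixed point problem for $(a',w)$. We work in the set where the $C^{5,1/2}\times C^{6,1/2}$ norm is at most $\eta$ on every interval $[s-1,s+1]$. This set is complete in the weighted norm.

On this set $\|\bar u\|_s\le C\eta$, so by \eqref{N} the set is mapped to itself. Integration from $0$ is bounded in the weighted norm. The map $a\mapsto\eta\Theta(a/\eta)$ is Lipschitz in $\|\cdot\|_s$ uniformly in $\eta$, because the derivatives of $a/\eta$ are bounded. So the fixed point map is a contraction in the weighted norm, with constant $C\eta$. Hence \eqref{sys} has a unique solution in this set, and it is Lipschitz in $(a_0,h)$ in the weighted norm.

By uniqueness, the translate by $t$ of this solution is the solution with initial value $a(t)$. Consequently $a'=F_h(a)$ for a Lipschitz function $F_h$, and $U=aw_0+w$ satisfies $\|\p_sU\|_s\le C|a'(s)|$. If $|a|\le\eta$ on $\R$, then $\bH[U,h]=0$, and $U$ is smooth by elliptic regularity. In particular, a zero of $F_h$ in $[-\eta,\eta]$ gives a link. Conversely, the links $u^\pm_h$ solve \eqref{sys}, so they give zeros $a_h^\pm=\lan u_h^\pm,w_0\ran$ of $F_h$.

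By the last hypothesis, $a^-_{h^\circ}\ne a^+_{h^\circ}$ and there is $a_0$ strictly between them with $F_{h^\circ}(a_0)\ne0$. For $h$ close to $h^\circ$ this $a_0$ lies between $a_h^-$ and $a_h^+$. The solution of $a'=F_h(a)$ through $a_0$ is then monotone and stays between these zeros. The corresponding $U=U_h$ has all the stated properties.
\end{proof}

We now choose the cross sections. The parameter $\de$ takes only the value $\de_0$ in Case I, and ranges over $(0,\de_0]$ in Case II.

\begin{lemma}\label{family}
Let $\de_0$ be small, and then let $\eta$ be small. There are smooth metrics $h_\de=(1-\de)^2h[P_\de]$, depending smoothly on $\de$, and a metric $h^\circ$, with the following properties. In Case I, $h^\circ=h_{\de_0}$. In Case II, $h^\circ=h^{\bar c}$ with $\bar c$ close to $1/\sqrt2$.
\begin{itemize}
\item[(a)] All $h_\de$ have the volume form $v\,d\mathrm{vol}_{h^1}$ of $h^\circ$, and $\Ric_{h_\de}\ge(n-1)e^{2\de}h_\de$.
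\item[(b)] Lemma \ref{orbit} applies to $h^\circ$ and the metrics $e^{-2W}h_\de$ close to $h^\circ$ on $\cU$.
\item[(c)] In Case II, $h_\de\to h^\circ$ as $\de\to0$, smoothly on compact subsets of $\{x<1\}$ and in the Gromov-Hausdorff sense. If $u$ is a function on $L$ with $\|u\|\le C\eta$, and $\de'\le\de$, then
\begin{equation}\label{static}
|\bH[u,h_\de]|_2\le C|\bH[u,h_{\de'}]|_2+C(\eta\de+\de^2).
\end{equation}
\end{itemize}
In both cases $|\bH[0,h_{\de_0}]|_2\le C\de_0^2$.
\end{lemma}

\begin{proof}
\emph{Case I.} Choose $\phi_0>0$ so small that the equator $L'$ given by $\phi\in\phi_0+\pi\mathbb Z$ is a graph over $L$ of norm less than $\eta^2$. Put
$$P_{\de_0}=(1-x^2)e^{2\psi_0},\qquad\psi_0=\chi_0(x)(\cos2\phi-\cos2\phi_0)^2,$$
where $\chi_0\ge0$ is supported in $(0,1)$, is not identically zero, and has $C^{10}$ norm so small that $\|\psi_0\|_{C^{10}(\Sp^n)}\le\eta^3$. Then (a) holds, because $(1-\de_0)^{-2}>e^{2\de_0}$.

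The area element of $\{\phi=\mathrm{const}\}$ in $h[P_{\de_0}]$ is $e^{-\psi_0}$ times the round one. Since $\p_\phi\psi_0=0$ on $L$ and on $L'$, both are minimal in every multiple of $h^\circ$. Their areas differ, since $\psi_0$ vanishes on $L'$ but not identically on $L$. Area is constant along a Lipschitz path of minimal hypersurfaces, so (b) holds.

\emph{Case II.} A graph $x=x(t)$, with $t=c\phi$, is minimal in $h^c$ if and only if $x(t)$ is an extremal of
$$\int x^6\Big(\frac{\dot x^2}{1-x^2}+1-x^2\Big)^{1/2}dt .$$
Let $x_*=\sqrt{6/7}$. For $0<a<1-x_*$, the extremal with $x(0)=x_*+a$ and $\dot x(0)=0$ is even and periodic. Its period is
$$T(a)=2\int\frac{A\,dx}{(1-x^2)\sqrt{x^{12}(1-x^2)-A^2}},$$
where $A$ is the value of $x^6\sqrt{1-x^2}$ at $x_*+a$, and the integral is taken between the two zeros of the radicand. These extremals are Otsuki's hypersurfaces \cite{O}. The function $T$ is real analytic. It tends to $\sqrt2\pi$ as $a\to0$ and to $\pi$ as $a\to1-x_*$ (see \cite{O}), so it is not constant.

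We can therefore choose an arbitrarily small $a$ with $T'(a)\ne0$ and $T(a)\ne\sqrt2\pi$. Put $\bar c=T(a)/2\pi$. For $c$ near $\bar c$, the metric $h^c$ has the link $0$ and a small nonzero link that depends continuously on $c$. By \eqref{Jc} and the inverse function theorem, $0$ is an isolated link for $h^{\bar c}$. So no path of links joins the two.

Fix a smooth convex function $q\ge0$ on $[0,1]$ that vanishes for $x\le\cos(\theta_0-z_0)$ and has $q(1)=1$. Put
$$P_\de=1-(1-\de^2)x^2-\de^2q(x)e^{k(x-1)} .$$
Here $k=k(\de)$ is determined by the linear equation $|P'_\de(1)|=2(1-\de)^n/\bar c$. It is positive and tends to $\infty$ as $\de\to0$. Then $(1-\de)^nc_{P_\de}=\bar c$. By \eqref{RicP}, $\Ric_{h_\de}\ge(n-1)\frac{1+\de}{1-\de}h_\de$. This proves (a).

On $\cU$ we have $P_\de=1-(1-\de^2)x^2$. The substitution $\tilde x=\sqrt{1-\de^2}\,x$ turns $h_\de|_\cU$ into a multiple of $h^{c}$ with $c=\sqrt{1-\de^2}\,c_{P_\de}$, and this $c$ tends to $\bar c$ as $\de\to0$. So the two links persist, and (b) follows.

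On $\cU$ we also have $h[P_\de]=h^c+O(\de^2)$ with $c=c_{P_\de}=\bar c+O(\de)$. Since $\bH[0,h^c]=0$ for every $c$, the derivative of $\bH[u,h^c]$ in $c$ is $O(\|u\|)$. This gives \eqref{static} and the last assertion.

Smooth convergence on compact subsets of $\{x<1\}$ is clear. By concavity $1-x\le P_\de\le C(1-x)$, so the $h_\de$ are uniformly bi-Lipschitz to $h^\circ$. Collapsing a thin neighborhood of $\{x=1\}$ onto $\{x=1\}$ gives $(1+o(1))$-Lipschitz maps from $(\Sp^n,h_\de)$ to $(\Sp^n,h^\circ)$ that are close to the identity. Conversely, curves can be pushed off $\{x=1\}$ with an arbitrarily small increase of their $h^\circ$-length. So the distance functions converge uniformly.
\end{proof}

\section{Blow-ups of limits of area-minimizing hypersurfaces}

We prove Theorems \ref{T1} and \ref{T2} by constructing data $(u,h)$ for Proposition \ref{correct}. The small constants are chosen in the order $\ep_1$, $\de_0$, $\ep_2$, $\eta$, $d_*$, and finally the numbers $K_j$.

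\subsection*{Step 1. The slow variable}
The volume form of $h_s$ will be $e^{-nW(s)}v\,d\mathrm{vol}_{h^1}$, where $W$ solves $W'=\cK(W)$ for a positive function $\cK$. For $j\ge1$ put
$$d_j=\frac{d_*}{j\log^2(j+1)},\qquad W_j=\pm10\sum_{i\ge j}d_i,\qquad I_j=[W_j-3d_j,W_j+3d_j].$$
With the sign $+$, the intervals $I_j$ accumulate at $W=0$ from above, which will correspond to $\rho\to0$. With the sign $-$, they accumulate from below, which will correspond to $\rho\to\infty$. The gap between $I_j$ and $I_{j+1}$ has length between $4d_j$ and $10d_j$.

Put $\de_j=\de_0$ in Case I, and $\de_j=8|W_j|$ in Case II. For small $d_*$ we have $|W|\le\de_j/4\le\de_0/4$ on $I_j$. Moreover, Lemmas \ref{orbit} and \ref{family} give a solution $U_j$ for the metric $e^{-2W_j}h_{\de_j}$, for every $j$. As $j\to\infty$, $U_j\to U:=U_{h^\circ}$.

We let $\cK$ equal a constant $K_j$ on $I_j$, and interpolate across each gap with a fixed cutoff profile. If the numbers $K_j/d_j$ are small, then $\k=\cK(W)$ satisfies $|\k^{(l)}|\le\k/2$ for $1\le l\le10$.

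In the gaps we take the \emph{rest data}
$$h_s=e^{-2W}h_{\de_0},\qquad u=0 .$$
There $\fe\le C\de_0^2$ and $\fm\le C\k$. By Lemma \ref{family}(a), the metric $e^{-2W}h_\de$ has Ricci curvature at least $n-1+\de$ whenever $|W|\le\de/4$. So \eqref{close} and \eqref{crit} hold in the gaps, with $\de=\de_0$, once $\de_0$ and the $K_j$ are small.

\subsection*{Step 2. One cycle}
Fix $j$ and write $K=K_j$. Define $s_j$ by $W(s_j)=W_j$, and put $t=s-s_j$ and $\tau=Kt/d_j$. Then $I_j$ corresponds to $|\tau|\le3$.

Choose a smooth function $\de(\tau)\in[\de_j,\de_0]$ equal to $\de_j$ for $|\tau|\le1$ and to $\de_0$ for $|\tau|\ge2$. Choose a cutoff $\chi(\tau)$ equal to $1$ for $|\tau|\le2$ and to $0$ near $|\tau|=3$. Put
$$\ell=\Big(\frac{\ep_2\de_j}K\Big)^{1/2},\qquad\sigma=\frac1\ell\int_{|t|\ge\ell}\|\p_sU_j\|_t\,dt .$$
We require $K$ to be so small that $\ell\ge1$, $(2\ell+1)K\le d_j$ and $K\le\ep_1\de_j$.

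There are times $t_\pm$ with $\ell\le\pm t_\pm\le2\ell$ and $\|\p_sU_j\|_{t_\pm}\le\sigma$. Let $\gamma(t)$ be smooth, equal to $t$ on $[t_-,t_+]$, and constant on each component of the complement of $[t_--\frac12,t_++\frac12]$. We take $0\le\gamma'\le1$, with higher derivatives bounded by universal constants. Define
\begin{equation}\label{data}
h_s=e^{-2W}h_{\de(\tau)},\qquad u(s,\cdot)=\chi(\tau)\,U_j(\gamma(t),\cdot).
\end{equation}
These agree with the rest data near $|\tau|=3$. We check \eqref{crit} with $\de=\de(\tau)$. Only the conditions on $\fe$ and $\fm$ need proof.

Suppose first that $t_-\le t\le t_+$. Then $u=U_j$, and $h_s$ is $e^{-2Kt}$ times the metric for which $U_j$ is a solution. Hence $\fe+\fm\le CK\ell$. Choosing $\ep_2$ with $C^2\ep_2\le\ep_1$ gives
$$\fm^2\le\ep_1\de_jK,\qquad\fe\le(\ep_1\de_jK)^{1/2}\le\ep_1\de_j .$$

Now suppose that $t\ge t_+$; the case $t\le t_-$ is the same. Let $C_j$ denote constants that are independent of $K$, and that in Case I depend only on $n$. All $s$-derivatives of $u$ of order at most six are $O(\sigma+K/d_j)$, and those of $h$ are bounded by $C_jK/d_j$. Therefore
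\begin{equation}\label{m2}
\fm\le C_j(\sigma+K/d_j).
\end{equation}
We claim that also
\begin{equation}\label{e2}
\fe\le C\Big(\frac\eta{\de_0}+\de_0\Big)\de(\tau)+C_j(\sigma+K/d_j).
\end{equation}
Where $\de(\tau)=\de_0$, this follows from $\|u\|_s\le C\eta$ and $|\bH[0,h_{\de_0}]|_2\le C\de_0^2$. Otherwise we are in Case II with $|\tau|\le2$. There $u$ differs by $O(\sigma)$ in $C^6$ from the $s$-independent function $\bar u=U_j(t_+,\cdot)$. The equation for $U_j$ gives $|\bH[\bar u,h_{\de_j}]|_2\le C\sigma$. By \eqref{static}, $|\bH[\bar u,h_{\de(\tau)}]|_2\le C(\sigma+\eta\de(\tau)+\de(\tau)^2)$. The $s$-dependence of $h$ adds at most $C_jK/d_j$. This proves \eqref{e2}.

For small $\de_0$ and $\eta/\de_0$, the first term in \eqref{e2} is at most $\ep_1\de(\tau)/2$. So \eqref{crit} holds if $C_j(\sigma+K/d_j)\le\frac12(\ep_1\de_jK)^{1/2}$. By the definitions of $\sigma$ and $\ell$, it suffices that
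\begin{equation}\label{choice}
C_j\int_{|t|\ge\ell}\|\p_sU_j\|_t\,dt\le\frac{(\ep_1\ep_2)^{1/2}\de_j}4,\qquad C_j^2K\le\frac{\ep_1\de_jd_j^2}{16}.
\end{equation}

In Case II both inequalities hold for all small $K$. Indeed, $U_j$ and $C_j$ do not depend on $K$, the integral in \eqref{Ubound} is finite, and $\ell\to\infty$ as $K\to0$. We choose $K_j$ so small that also $\ell\ge j$.

In Case I the first inequality follows from \eqref{Ubound} once $\eta$ is small compared with $\ep_2$ and $\de_0$. All remaining requirements hold, for every $j$, with
\begin{equation}\label{Kj}
K_j=\ep_3d_j^2
\end{equation}
and one small constant $\ep_3>0$.

In both cases $\ell\to\infty$ as $j\to\infty$. Also \eqref{close} holds, its left side being at most $C(\de_0+\eta)+C_jK/d_j$.

\subsection*{Step 3. The two ends}
For the sign $+$, we continue the rest data over an interval of length $d_1$ to the right of $I_1$. We let $\cK$ vanish linearly, with small slope, at its right endpoint. Then $s$ ranges over $\R$, and we obtain data with infinitely many cycles as $\rho\to0$.

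Next we close up the space smoothly at $\rho=0$. For the sign $+$ we keep the data for $W\ge\min I_i$, where $i$ is arbitrary. For the sign $-$ we keep all cycles and put $i=1$. In the next interval of length $d_i$ to the left we use the rest data, and decrease $\cK$ to a small constant $K_0$. We then continue with $u=0$ and with the following metrics, which lead to the unit sphere.

For $0\le t\le1$ let
$$P^t=(1-x^2)e^{2t\psi_0}\ \text{ in Case I},\qquad P^t=(1-t)(1-x^2)+tP_{\de_0}\ \text{ in Case II}.$$
Then $\Ric_{h[P^t]}\ge(n-1)(1-\de_0^2)h[P^t]$, by the smallness of $\psi_0$ or by \eqref{RicP}. Moreover $c_{P^t}$ is nonincreasing in $t$. Choose a smooth nonincreasing function $t(\lambda)$, equal to $1$ for $\lambda\le1-\de_0/2$ and to $0$ for $\lambda\ge1-\de_0/4$. Consider the metrics
$$\lambda^2h[P^{t(\lambda)}],\qquad\lambda<1 .$$
The rest metrics are members of this family with $\lambda\le1-\de_0/2$. The relation $ve^{-nW}=\lambda^nc_{P^{t(\lambda)}}$ defines $W$ as a function of $\lambda$ with negative derivative. So this family extends our data smoothly down to the value $W_{\min}$ that corresponds to $\lambda=1$.

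Where $\lambda\le1-\de_0/4$ we take $\cK=K_0$. There the Ricci curvature is at least $n-1+\de_0/2$, and $\fe\le C\de_0^2$. Also $\fm\le C'K_0$, with $C'$ independent of $K_0$. So \eqref{close} and \eqref{crit} hold for small $K_0$.

Where $\lambda\ge1-\de_0/4$ the metric is $h_s=e^{-2\varpi}h^1$, with $\varpi=W-W_{\min}$. There $\bH=0$, so no correction is made. We take $\cK=K_0\,\chi_1(\varpi/K_0)$, where $\chi_1$ is smooth and nondecreasing, $\chi_1(y)=2y$ near $0$, and $\chi_1(y)=1$ for $y\ge1$. Then \eqref{close} holds, and $g=d\rho^2+F^2h^1$ with $F=\rho e^{-\varpi}$. We compute
$$F'=e^{-\varpi}(1-\k)\in(0,1),\qquad\rho F''=-e^{-\varpi}\k(1+\cK'-\cK)<0 .$$
Near $\rho=0$ we have $\varpi=\mathrm{const}\cdot\rho^2$. So $g$ extends smoothly to the origin and has positive sectional curvature in this region.

\subsection*{Step 4. Conclusion}
Apply Proposition \ref{correct}. With the sign $-$ we obtain a complete manifold $N=\R^{n+1}$ with $\Ric>0$, and an area-minimizing boundary $M$. With the sign $+$ we obtain such a pair $(N_i,M_i)$ for each $i$. The data with all cycles and no closing up give $(N_\infty,M_\infty)$.

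In each of these spaces $\rho$ is the distance from the origin, and $W\le\de_0/4$. So balls about the origin have volume at least $ve^{-n\de_0/4}\omega_{n+1}r^{n+1}$. In Case I we have $v=(1-\de_0)^n$, which gives \eqref{amb} for small $\de_0$. In that case $M$ and $M_i$ are also smooth at the origin, where they are equatorial discs. The pair $(N_i,M_i)$ coincides with $(N_\infty,M_\infty)$ outside a ball about the origin whose radius tends to $0$. Hence $(N_i,M_i,p_i)\to(N_\infty,M_\infty,p_\infty)$.

Now rescale by $r_j=e^{s_j}$. On each bounded interval of $t$ we have $u(s_j+t,\cdot)=U_j(t,\cdot)$ for large $j$, and $\fe\le CK_j(1+|t|)\to0$. By Lemmas \ref{orbit} and \ref{family}, the rescaled ambient spaces converge to the cone over $(\Sp^n,h^\circ)$. The rescaled hypersurfaces converge to $M^*=\Sigma_U\cup\{o\}$, in $C^1$ away from $o$. Since $\p_sU\not\equiv0$, the set $M^*$ is not a cone.

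The hypersurface $\Sigma_U$ is minimal and lies in the smooth part of the cone, so it satisfies \eqref{mono}. The integrand there does not vanish identically. Hence $R^{-n}\cH^n(M^*\cap B_R(o))$ is not constant in $R$. For each $R$ this number is the limit of the area ratios of $M$, or of $M_\infty$, at the radii $Rr_j$. Here we use that the area in a ball of radius $r$ about the origin is $O(r^n)$. So the area ratios of $M$ and of $M_\infty$ have no limit. Case I proves Theorem \ref{T1}.

In Case II the cone over $h^\circ$ is $\R^7\times C\Sp^1_{\bar c}$, which proves Theorem \ref{T2} for $n=8$. For $n>8$ take products with $\R^{n-8}$. \qed

\section{A monotonicity formula with sharp error}

We prove Theorem \ref{T3}. From now on $C$ depends on $n$ and $\Lambda$, and all sets are taken inside $B_2(p)$. Write $M=\p E$, and let $\nu$ be the outer normal. The Cheng-Yau gradient estimate gives $|\na b|\le C$.

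Comparison with $E\cup B_t(p)$ gives $\cH^n(M\cap B_t(p))\le Ct^n$. Comparison with $E\cup\{f>t\}$ and the co-area formula give the trace inequality
\begin{equation}\label{trace}
\int_Mf\le\int_{N\setminus E}|\na f|
\end{equation}
for compactly supported Lipschitz functions $f\ge0$ on the closure of $N\setminus E$.

Since $b^{1-n}$ is harmonic, $\Delta b^2=2(n+1)|\na b|^2$. So $B=\Hess b^2-2|\na b|^2g$ is trace free. Differentiating $|\na b^2|^2=4b^2|\na b|^2$ and commuting derivatives, we get
\begin{equation}\label{divB}
\na|\na b|^2=\frac{B(\na b)}b,\qquad\dv B=\Ric(\na b^2)+\frac{2n}bB(\na b).
\end{equation}
These imply Colding's identity \cite{C}
$$2\Delta\big(|\na b|^2b^{1-n}\big)=b^{-n-1}\big(|B|^2+\Ric(\na b^2,\na b^2)\big).$$

Put $\Ric_+=\Ric+ng\ge0$ and $b_1=1/(32\Lambda)$. Integrate the identity against a cutoff function of $b$ that equals $1$ on $[t,8b_1]$ and is supported in $[t/2,16b_1]$. Its Laplacian is $O(b^{-2})$ on two dyadic shells and vanishes elsewhere. Letting $t\to0$ gives
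\begin{equation}\label{energy}
\int_{\{b<8b_1\}}b^{-n-1}\big(|B|^2+\Ric_+(\na b^2,\na b^2)\big)\le C .
\end{equation}
For $2^{-k}\le b_1$, let $e_k^2$ be the same integral over $\{2^{-k-3}<b<2^{-k+3}\}$. Then $\sum_ke_k^2\le C$. Fix a smooth $\chi\ge0$ supported in $[\frac12,2]$ with $\sum_{k\in\mathbb Z}\chi(2^kt)=1$ for $t>0$.

\begin{lemma}\label{traceB}
For $2^{-k}\le b_1$ we have $\displaystyle\Big|\int_M\chi(2^kb)\,b^{-n}B(\nu,\nu)\Big|\le C(e_k+4^{-k})$.
\end{lemma}

\begin{proof}
Multiply distances and $b$ by $2^k$. Then $\Ric_+=\Ric+n4^{-k}g$, and $\Omega=\{\frac18<b<8\}$ has volume at most $C$. Put $\zeta_0=\chi(b)b^{-n}$.

The singular set of $M$ has dimension at most $n-7$. By \cite{HP} there are smooth functions $0\le\zeta_1\le1$ that vanish near it in $\overline\Omega$, and that tend to $1$ in $W^{2,2}(\Omega)$ and pointwise off the singular set. Put $\zeta=\zeta_0\zeta_1$. If $\zeta_1$ is close enough to $1$ in $W^{2,2}$, there is a Lipschitz function $\xi\ge|\na\zeta|$, supported in $\{\frac14\le b\le4\}$, with $\|\xi\|_{W^{1,2}}\le C$. For instance, add to $\zeta_0|\na\zeta_1|$ a multiple of a cutoff function of $b$.

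By \eqref{trace}, the functional $f\mapsto\int_M\zeta f$ has norm at most $C$ on $W_0^{1,2}(\Omega)$. So there is $w\in W^{1,2}_0(\Omega)$ with
$$-\Delta w+w=\zeta\,\cH^n|_M,\qquad\|w\|_{W^{1,2}}\le C .$$
This function is continuous in $\Omega$, and smooth off $M\cap\operatorname{spt}\zeta$. It is smooth up to the regular part of $M$ from each side. Let $[\,\cdot\,]$ denote the value outside $E$ minus the value inside. Then $[\na w]=-\zeta\nu$.

We estimate $\Hess w$ by a Reilly-type computation, in which minimality cancels the curvature terms from the two sides, as in Choi-Wang \cite{CW}. For $Y$ tangent to $M$ we have $[\Hess w(Y,\nu)]=-Y\zeta$. Since $M$ is minimal, $\Hess w(\nu,\nu)=w-\Delta_Mw$ on both sides. Therefore
$$-\int_M[\Hess w(\na w,\nu)]=\int_M\big(\lan\na_M\zeta,\na_Mw\ran+\zeta(w-\Delta_Mw)\big)=\int_M\big(2\lan\na_M\zeta,\na_Mw\ran+\zeta w\big).$$

Let $\varphi$ be a cutoff function of $b$, supported in $\Omega$ and equal to $1$ on $\{\frac14\le b\le4\}$. Put
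$$A^2=\int_{\Omega\setminus M}\varphi^2\big(|\Hess w|^2+\Ric_+(\na w,\na w)\big).$$
Multiply Bochner's formula for $w$ by $\varphi^2$, and integrate over the two sides of $M$. With the preceding identity we obtain
$$A^2\le C+CA+2\int_M\xi|\na_Mw| .$$
Apply \eqref{trace} to $\xi|\na w|$. The last integral is at most $\int_{\Omega\setminus E}(\xi|\Hess w|+|\na\xi||\na w|)\le CA+C$. Hence $A\le C$.

Finally, the divergence theorem and $[\na w]=-\zeta\nu$ give
$$\int_M\zeta B(\nu,\nu)=\int_{\Omega\setminus M}\dv\big(\varphi B(\na w)\big)=\int_{\Omega\setminus M}\Big(\varphi\lan B,\Hess w\ran+\varphi\lan\dv B,\na w\ran+B(\na w,\na\varphi)\Big).$$
Use \eqref{divB}, the Cauchy-Schwarz inequality for the nonnegative form $\Ric_+$, and $A\le C$. The right side is then at most $C(e_k+4^{-k})$ in absolute value. Letting $\zeta_1\to1$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
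On $M$ we have
$$\dv_M(b^{-n}\na b^2)=b^{-n}\big(2n\lan\na b,\nu\ran^2-B(\nu,\nu)\big).$$
Let $k_0$ be the least integer with $2^{-k_0}\le b_1$. Choose $k_0\le k_1\le C\log(1/r)$ with $2^{-k_1}\le r/\Lambda$, and put $f(t)=\sum_{k=k_0}^{k_1}\chi(2^kt)$. Since $M$ is stationary,
$$2n\int_Mf(b)\frac{\lan\na b,\nu\ran^2}{b^n}=\int_Mf(b)\frac{B(\nu,\nu)}{b^n}-2\int_Mf'(b)\,b^{1-n}|\na_Mb|^2 .$$
The last integrand is supported on two dyadic shells, so that term is bounded by $C$. By Lemma \ref{traceB} and \eqref{energy}, the first term on the right is at most
$$C\sum_{k=k_0}^{k_1}(e_k+4^{-k})\le C\sqrt{k_1}.$$
The region $B_1(p)\cap\{b\ge2^{-k_0}\}$ contributes at most $C$ to \eqref{sqrt}. This proves \eqref{sqrt}.

For sharpness, take the manifold of Theorem \ref{T1}(i). Its volume form is radial, so
$$b^{1-n}=\int_\rho^\infty t^{-n}e^{nW(\log t)}\,dt$$
is harmonic. Both $b/\rho$ and $db/d\rho$ are bounded above and below by positive constants. By Step 4 of \S5, every cycle with large $j$ contributes at least a fixed positive amount to $\int_Mb^{-n}\lan\na b,\nu\ran^2$.

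By \eqref{Kj}, the $j$-th cycle and the following gap occupy an $s$-interval of length $O(1/d_j)=O(j\log^2(j+1))$. So the first $J$ cycles lie in a ball $B_R(p)$ with $\log R=O(J^2\log^2J)$. Hence the integral over $M\cap B_R(p)\setminus B_1(p)$ is at least $c\sqrt{\log R}/\log\log R$ for large $R$. Rescaling by $r=1/R$ completes the proof.
\end{proof}

Call a scale $r$ \emph{$\ep$-conical} if there are a metric cone with vertex $o$, a closed dilation-invariant subset $M'$ of it, and a pointed $\ep r$-Hausdorff approximation $B_r(p)\to B_r(o)$ that maps $M\cap B_r(p)$ within Hausdorff distance $\ep r$ of $M'\cap B_r(o)$.

\begin{corollary}\label{count}
In Theorem \ref{T3}, suppose also that $p\in M$ and $\cH^{n+1}(B_1(p))\ge v>0$. Then at most $C(n,\Lambda,v,\ep)\sqrt k$ of the scales $2^{-1},\dots,2^{-k}$ fail to be $\ep$-conical.
\end{corollary}

\begin{proof}
Fix $\de>0$. By Bishop-Gromov comparison and \eqref{sqrt}, all but $C(n,\Lambda,\de)\sqrt k$ of these scales $r$ have three properties:
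\begin{itemize}
\item $r\le\de^2$;
\item the volume ratio at $p$ changes by at most $\de$ between the radii $\de r$ and $r/\de$;
\item the integral of $b^{-n}\lan\na b,\nu\ran^2$ over $M\cap B_{r/\de}(p)\setminus B_{\de r}(p)$ is at most $\de$.
\end{itemize}
We claim that such a scale is $\ep$-conical if $\de$ is small.

Otherwise take counterexamples with $\de\to0$, and rescale them to $r=1$. Along a subsequence, the ambient spaces converge to a metric cone with radial function $\rho$, by \cite{CC0,CC1}. By the compactness theorem for perimeter minimizers \cite{MS}, the sets $E_i$ converge in $L^1_{loc}$ to a minimizer $E_\infty$, and $M_i\to\p E_\infty$ locally in the Hausdorff sense.

Away from the vertex, the functions $b_i^{1-n}$ converge locally uniformly and in $W^{1,2}$ to a harmonic function \cite{AH}. This function is comparable to $\rho^{1-n}$, so by separation of variables it is a constant multiple of $\rho^{1-n}$.

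Let $f$ be Lipschitz with compact support away from the vertex. Let $f_i$ be uniformly Lipschitz functions converging to $f$ in $W^{1,2}$, supported in a fixed annulus. Then
$$\int_{E_i}\big(\lan\na f_i,\na b_i^2\ran+2(n+1)f_i|\na b_i|^2\big)=\int_{M_i}f_i\lan\na b_i^2,\nu\ran\longrightarrow0 .$$
In the limit, $\int_{E_\infty}(\rho\,\p_\rho f+(n+1)f)=0$ for all such $f$. So $E_\infty$ is invariant under dilations, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} L. Ambrosio, S. Honda, Local spectral convergence in $RCD^*(K,N)$ spaces, Nonlinear Anal. 177 (2018), 1-23.

\bibitem{BW} A. Bellati, K.-H. Wang, Quantitative volume estimate on singular sets of one-phase free boundary problems in Ricci limit spaces, arXiv:2610.20986.

\bibitem{CC0} J. Cheeger, T. H. Colding, Lower bounds on Ricci curvature and the almost rigidity of warped products, Ann. of Math. 144 (1996), 189-237.

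\bibitem{CC1} J. Cheeger, T. H. Colding, On the structure of spaces with Ricci curvature bounded below. I, J. Differential Geom. 46 (1997), 406-480.

\bibitem{CW} H. I. Choi, A.-N. Wang, A first eigenvalue estimate for minimal hypersurfaces, J. Differential Geom. 18 (1983), 559-562.

\bibitem{C} T. H. Colding, New monotonicity formulas for Ricci curvature and applications. I, Acta Math. 209 (2012), 229-263.

\bibitem{CN} T. H. Colding, A. Naber, Characterization of tangent cones of noncollapsed limits with lower Ricci bounds and applications, Geom. Funct. Anal. 23 (2013), 134-148.

\bibitem{DP} G. De Philippis, E. Paolini, A short proof of the minimality of Simons cone, Rend. Semin. Mat. Univ. Padova 121 (2009), 233-241.

\bibitem{D} Q. Ding, Area-minimizing hypersurfaces in manifolds of Ricci curvature bounded below, J. Reine Angew. Math. 798 (2023), 193-236; arXiv:2107.11074.

\bibitem{DJX} Q. Ding, J. Jost, Y. L. Xin, Existence and non-existence of area-minimizing hypersurfaces in manifolds of non-negative Ricci curvature, Amer. J. Math. 138 (2016), 287-327.

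\bibitem{FMS} F. Fiorani, A. Mondino, D. Semola, Monotonicity formula and stratification of the singular set of perimeter minimizers in RCD spaces, arXiv:2307.06205.

\bibitem{HP} R. Harvey, J. Polking, Removable singularities of solutions of linear partial differential equations, Acta Math. 125 (1970), 39-56.

\bibitem{L} G. Lawlor, A sufficient criterion for a cone to be area-minimizing, Mem. Amer. Math. Soc. 91 (1991), no. 446.

\bibitem{LY} P. Li, S.-T. Yau, On the parabolic kernel of the Schr\"odinger operator, Acta Math. 156 (1986), 153-201.

\bibitem{Mi} A. Mielke, Reduction of quasilinear elliptic equations in cylindrical domains with applications, Math. Methods Appl. Sci. 10 (1988), 51-66.

\bibitem{MS} A. Mondino, D. Semola, Weak Laplacian bounds and minimal boundaries in non-smooth spaces with Ricci curvature lower bounds, arXiv:2107.12344.

\bibitem{Mo} F. Morgan, Area-minimizing surfaces in cones, Comm. Anal. Geom. 10 (2002), 971-983.

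\bibitem{NV} A. Naber, D. Valtorta, The singular structure and regularity of stationary varifolds, J. Eur. Math. Soc. 22 (2020), 3305-3382.

\bibitem{O} T. Otsuki, Minimal hypersurfaces in a Riemannian manifold of constant curvature, Amer. J. Math. 92 (1970), 145-173.

\bibitem{S} L. Simon, Lectures on geometric measure theory, Australian National University, Canberra, 1983.

\end{thebibliography}

\end{document}
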